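# Compactness of Steklov isospectral domains in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Steklov isospectral families of smooth bounded domains in ℝ³ are compact in the C^∞ topology, modulo rigid motions. There is no hypothesis on curvature, topology or the number of boundary components. The same holds in hyperbolic space and in every closed Riemannian 3-manifold. In particular, the Steklov spectrum determines the diffeomorphism type and the isotopy class of a domain up to finitely many possibilities. The proof uses the Guillemin–Wodzicki residues of all even powers of the Dirichlet-to-Neumann operator.

## 1. Introduction

Let Ω be a compact connected Riemannian manifold with smooth boundary Σ. Its Steklov eigenvalues 0 = σ₀ < σ₁ ≤ … are the eigenvalues of the Dirichlet-to-Neumann operator Λ on Σ. The isospectral compactness problem asks whether domains with a fixed spectrum can degenerate.

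### Previous results

For planar domains and the Dirichlet Laplacian, compactness is due to Melrose [Me] and Osgood–Phillips–Sarnak [OPS].

For the Steklov spectrum of simply connected planar domains, Edward [Ed] proved H^s compactness for s < 5/2, and Jollivet–Sharafutdinov [JS] proved C^∞ compactness. Jin and Wang [JW1, JW2] recently extended the latter result to all smooth planar domains, answering [CGGS, Open Question 8.5]. Noncongruent Steklov isospectral planar domains exist [HST].

The planar Steklov proofs depend on conformal maps. For Euclidean domains of dimension greater than two, I know of no earlier general compactness theorem, for either the Steklov or the Laplace spectrum (for the latter, see [DH]). The known Steklov results concern particular spectra. Euclidean balls are spectrally determined (Polterovich–Sher [PS], Speciel [Sp]). So are geodesic balls in three-dimensional space forms and concentric shells in ℝ³ (Wang–Yun [WY]).

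For the Laplacian on *closed* 3-manifolds, compactness was recently proved by Li–Wu–Zhou [LWZ], completing work of Anderson [An] and Brooks–Perry–Petersen [BPP].

### New results

Throughout, M is a fixed connected Riemannian covering space of a closed Riemannian 3-manifold. Examples are ℝ³, ℍ³ and every closed connected 3-manifold.

A *domain* in M is a compact connected smooth 3-manifold Ω with boundary Σ ≠ ∅, together with an immersion F: Ω → M that is injective on the interior. It carries the pulled-back metric. This includes all ordinary smooth bounded domains. It also allows the boundary to touch itself from the outside, which makes the class closed under limits.

**Theorem A.** *Let M be ℝ³, ℍ³ or a closed Riemannian 3-manifold. Let (Ω_j, F_j) be domains in M with the same Steklov spectrum. After passing to a subsequence, there are a domain (Ω, F) with that spectrum, diffeomorphisms Φ_j: Ω → Ω_j and isometries I_j of M such that*
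$$I_j\circ F_j\circ\Phi_j\to F\quad\text{in }C^\infty(\Omega,M).$$
*Consequently an isospectral family contains finitely many diffeomorphism types, and its embedded members lie in finitely many ambient isotopy classes.*

Theorem A follows from uniform estimates that need less than isospectrality. Call a family *asymptotically isospectral* if any two members satisfy σ_i(Ω) − σ_i(Ω′) = O(i^{−n}) for every n. No uniformity is required here.

Let h be the second fundamental form of Σ. The *collar width* δ(Ω) is the supremum of those t for which the normal exponential map embeds Σ × [0,t) in Ω.

**Theorem B.** *Let 𝓕 be an asymptotically isospectral family of domains in M. There are constants C and C_k such that, for every Ω ∈ 𝓕:*

*(a) Σ has at most C components, and sup_Σ |∇^k h| ≤ C_k for all k ≥ 0;*

*(b) log(1/δ(Ω)) ≤ C(1 + #{i : σ_i(Ω) ≤ C}).*

### Method

Wang and Yun [WY] used the residues Res Λ and Res Λ² as spectral invariants, and exploited the positivity of the second to recognize round spheres. We develop this idea into a priori estimates for arbitrary spectra.

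1. Res Λ² shows that a boundary component can degenerate only by shrinking to a round point (§§3–4).
2. Residues do not detect small round spheres. We exclude these by proving that their wave trace singularities cannot cancel (§5).
3. We compute the leading coefficient of every Res Λ^{2k} and prove that it is positive. This bounds all derivatives of h (§6).
4. Test functions bound the collar width (§7).

The use of an extremal closed geodesic in step 2 is in the spirit of [LWZ]. Their geodesic is shorter than the conjugate radius, whereas ours have about twice that length. We therefore use broken geodesics, as in [CdV], and a *maximum* of the length. The interpolation scheme in step 3 is the classical one [Me, OPS, BPP].

## 2. Notation and quoted results

Let ν be the inward unit normal, so that h is positive on the boundary of a Euclidean ball. Write g, ∇ and K for the metric, connection and Gauss curvature of Σ. If κ₁, κ₂ are the principal curvatures, put
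$$H=\tfrac12(\kappa_1+\kappa_2),\qquad D=\tfrac12|\kappa_1-\kappa_2|.$$
Then |h|² = 2H² + 2D² and K = H² − D² + O(1). Unless stated otherwise, constants depend only on M and 𝓕.

For a classical pseudodifferential operator Q on a closed surface, with degree −2 symbol q₋₂, the Guillemin–Wodzicki residue is
$$\operatorname{Res}Q=\int\!\!\int_{|\xi|=1}q_{-2}(x,\xi)\,d\xi\,dx.$$
It vanishes on commutators and on smoothing operators. We use the following known facts.

**(F1) Heat invariants** [DG, PS, Liu; WY, §2]. As t → 0⁺,
$$\operatorname{Tr}e^{-t\Lambda}\sim\sum_{j\ge0}a_jt^{j-2}+\sum_{m\ge1}\frac{(-1)^{m+1}}{4\pi^2m!}\operatorname{Res}(\Lambda^m)\,t^m\log t,$$
where
$$a_0=\frac{|\Sigma|}{2\pi},\qquad a_2=\frac1{48\pi}\int_\Sigma(4H^2-D^2)+O(|\Sigma|).$$
The error is the integral of a linear expression in the ambient curvature.

**(F2) Structure of the residues** [WY, §3.3 and Proposition 5.1]. Res Λ^m is a universal linear combination of integrals over Σ of complete contractions of tensors
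$$\mathcal R\otimes\nabla^{i_1}h\otimes\dots\otimes\nabla^{i_q}h,\qquad w+\sum_l(i_l+1)=m+2.\tag{1}$$
Here 𝓡 is a possibly empty product of ambient covariant derivatives of the curvature tensor of M, with ν inserted in some slots. A j-th derivative of curvature has weight j + 2, and w is the total weight of 𝓡.

**(F3) The second residue** [WY, Theorem 1.4].
$$\operatorname{Res}\Lambda^2=\frac\pi8\int_\Sigma\big(|\nabla H|^2+H^2D^2+D^4\big)+O\Big(\int_\Sigma(1+|h|^2)\Big).$$
To obtain this form, substitute H₂ = H² − D² and R^⊤ = 2H₂ + O(1) in the cited formula and discard the divergences. The error vanishes if M is flat.

**(F4) The wave group** [LU; DG, §1]. We have Λ = √(−Δ_Σ) + B, where B has order zero and principal symbol
$$\tfrac12h(\xi,\xi)/|\xi|^2-H.$$
Let P_S be the diagonal block of Λ on a component S of Σ. Then Λ − ⊕P_S is smoothing, so Tr e^{−itΛ} − ∑_S Tr e^{−itP_S} is smooth. For t > 0, the trace Tr e^{−itP_S} is smooth away from the lengths of closed geodesics of S.

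For t in an interval I ⋐ (0, inj S), the kernel of e^{−itP_S} is, modulo a smooth function,
$$\int_0^\infty e^{i\theta(d(x,y)-t)}a(x,y,\theta)\,d\theta.\tag{2}$$
Here a is a classical symbol of order 1/2. For d(x,y) ∈ I, its principal part is
$$(2\pi)^{-3/2}e^{-i\pi/4}\,\theta^{1/2}J^{-1/2}e^{-i\beta},\qquad \beta=\int_\gamma\big(\tfrac12h(\gamma',\gamma')-H\big)ds.$$
The curve γ is the minimizing geodesic between x and y. The number J > 0 is the endpoint value of the solution of J″ + KJ = 0, J(0) = 0, J′(0) = 1 along γ. For B = 0 this is the Hadamard parametrix, and the factor e^{−iβ} comes from the transport equation.

For two members of 𝓕, the difference of the heat traces is smooth on [0,∞) and vanishes at 0. The difference of the wave traces is smooth on ℝ. Both statements follow by termwise differentiation. Hence a₀, a₂ and all Res Λ^m are constant on 𝓕. Applying (F4) to one member also gives t₀ > 0 such that
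$$\operatorname{Tr}e^{-it\Lambda}\text{ is smooth on }(0,t_0)\text{ for every member of }\mathcal F.\tag{3}$$

Finally, apply Nash's theorem to the closed manifold covered by M. This gives an isometric immersion M → ℝ^N with bounded second fundamental form. The induced immersion f: Σ → ℝ^N has second fundamental form bounded by |h| + C.

## 3. The estimate from the second residue

**Lemma 1.** *On 𝓕, the number of components of Σ is bounded, and*
$$\int_\Sigma\big(|h|^2+|\nabla h|^2+D^4\big)\le C.$$

*Proof.* By (F1), the area is fixed and ∫H² ≤ C + ¼∫D². Thus (F3) gives
$$\int\big(|\nabla H|^2+H^2D^2+D^4\big)\le C+C\int D^2\le C'+\tfrac12\int D^4 .$$
This bounds the left side, and hence also ∫|h|².

Integration by parts and the Ricci identity give the Simons-type formula
$$\int\nabla_ah_{bc}\nabla_bh_{ac}=\int\big(|\operatorname{div}h|^2-4KD^2\big).$$
By the Codazzi equation, ∇_a h_{bc} − ∇_b h_{ac} = O(1) and div h = 2∇H + O(1). The left integrand equals |∇h|² − ½|∇_a h_{bc} − ∇_b h_{ac}|². Since −KD² ≤ D⁴ + CD², we obtain ∫|∇h|² ≤ C.

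By Willmore's inequality, the squared mean curvature of any closed immersed surface in ℝ^N has integral at least 4π. So 4π times the number of components is at most ∫(H² + C). ∎

## 4. Small components are round

We measure scale with graph charts, following Langer [La]. A component S of Σ is *r-graphical at q* if there is a smooth map φ from {y ∈ T_qS : |y| < r} to S such that
$$\varphi(0)=q,\qquad f(\varphi(y))=f(q)+y+u(y),\qquad u(y)\perp T_qS,\qquad\|Du\|\le1 .$$
Such a map is a chart in which the metric lies between the Euclidean metric and twice the Euclidean metric. Its image contains the intrinsic ball B(q,r). Define
$$\rho(S)=\sup\{r\le1: S\text{ is }r\text{-graphical at every point}\}>0.$$

Put r = ρ(S)/2 and multiply all lengths by 1/r. In this normalization every point q has a chart U_q over the unit disc. The second fundamental form of f is bounded by |h| + Cr, and Lemma 1 becomes
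$$\int_S|h|^2\le C,\qquad\int_S\big(|\nabla h|^2+D^4\big)\le Cr^2.\tag{4}$$
For a unit-speed geodesic γ of S, write T = (f∘γ)′ ∈ ℝ^N.

**Lemma 2.** *In this normalization there is a uniform ℓ > 0 with the following property. Every geodesic γ: [0,ℓ] → S satisfies |T(s) − T(0)| ≤ 1/2, and*
$$\int_\gamma v^2\,ds\le C\|v\|^2_{W^{1,2}(U_{\gamma(0)})}\tag{5}$$
*for all Lipschitz functions v. In particular, S has no closed geodesic of length at most ℓ.*

*Proof.* Suppose |T − T(0)| ≤ 1/2 on [0,s₁], where s₁ ≤ 1/2. In the chart at γ(0), take T(0) as the first coordinate direction. Then dy₁/ds ≥ 1/2, so the segment is a graph over the y₁-axis inside the disc of radius 1/2.

Apply the one-dimensional Sobolev inequality on the segments {y₁} × [−1/2, 1/2] and integrate in y₁. This gives (5) on [0,s₁]. Taking v = |h| + Cr and using (4), we find
$$|T(s_1)-T(0)|\le\int_0^{s_1}(|h|+Cr)\,ds\le C\sqrt{s_1}.$$
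Choose ℓ ≤ 1/2 with C√ℓ ≤ 1/4. By continuity, the assumed inequality then persists up to s₁ = ℓ. The last assertion holds because ∫T ds = 0 on a closed geodesic. ∎

Consider a sequence of boundary components, dilated by factors tending to infinity. Call it *asymptotically round* if there are signs ε_j = ±1 such that, for every fixed R,
$$\sup_\gamma\int_\gamma|h-\varepsilon_jg|^2\,ds\to0.\tag{6}$$
The supremum is over all geodesic segments of length at most R. A further dilation by factors tending to 1 preserves this property.

**Lemma 3.** *Let S_j be boundary components of members of 𝓕, with ρ(S_j) → 0. Then there are r_j → 0 such that the surfaces r_j^{−1}S_j are asymptotically round.*

*Proof.* Use the normalization (4) and omit the index j. By the definition of ρ, there is a point q₀ at which S is not 4-graphical.

Let c(q) be the mean of H on U_q. By (4) and the Poincaré inequality, |c(q)| ≤ C and
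$$\|H-c(q)\|_{W^{1,2}(U_q)}+\|D\|_{W^{1,2}(U_q)}=o(1)$$
uniformly in q. If d(q,q′) ≤ 1/2, then U_q ∩ U_{q′} contains B(q,1/2), whose area is bounded below. Hence c(q) − c(q′) = o(1).

Set c = c(q₀). It follows that c(q) = c + o(1) on each ball B(q₀,R) of fixed radius. Since |h − cg|² = 2(H − c)² + 2D², Lemma 2 gives
$$\int_\gamma|h-cg|^2\,ds=o(1)\tag{7}$$
uniformly over geodesics of length at most R that start in B(q₀,R).

We claim that |c| ≥ c₀ > 0 for large j. Otherwise c → 0 along a subsequence. By (7), the second fundamental form of f then has integral o(1) along all geodesics of length 10 from q₀. So all tangent planes over B(q₀,10) are within o(1) of T_{q₀}S.

The projection of this ball to T_{q₀}S is therefore a local diffeomorphism that multiplies lengths by at least 0.9. Radial segments of length less than 4 lift to paths from q₀ of length less than 5. The endpoints of the lifts define a smooth map φ, which shows that S is 4-graphical at q₀. This contradiction proves the claim.

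By (7) and the Gauss equation, ∫_γ|K − c²| = o(1). By Gronwall's inequality, the Jacobi solution along each geodesic from q₀ is |c|^{−1} sin(|c|s) + o(1) on bounded intervals. Each such geodesic thus has a conjugate point before time 2π/c₀. Hence S = B(q₀, 2π/c₀), and (7) holds for all starting points. A further dilation by |c| gives (6). ∎

For a surface S, define
$$L(x_1,x_2,x_3)=d(x_1,x_2)+d(x_2,x_3)+d(x_3,x_1).$$
Let L_S be the maximum of L over triples whose three distances are all at most 4π/5.

**Lemma 4.** *For an asymptotically round sequence:*

*(i) closed geodesics have length at least 2π − o(1), and inj S ≥ π − o(1);*

*(ii) L_S = 2π + o(1), and for large j there is a triple whose three distances all equal L_S/3.*

*Proof.* Regard ν as a vector in ℝ^N. By (6), along geodesics of bounded length we have T′ = εν and ν′ = −εT, up to errors that are o(1) in L¹. Therefore, uniformly,
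$$\begin{aligned}T(s)&=T(0)\cos s+\varepsilon\nu(0)\sin s+o(1),\\ \nu(s)&=\nu(0)\cos s-\varepsilon T(0)\sin s+o(1).\end{aligned}\tag{8}$$
Similarly, the Jacobi solution is sin s + o(1) in C¹. So the first conjugate point on every geodesic occurs at time π + o(1), and diam S ≤ π + o(1).

If a closed geodesic has length l ≤ 2π, then (8) forces l = o(1) or l = 2π − o(1). The first case contradicts ∫T ds = 0. Klingenberg's lemma now gives (i).

By (8) and the diameter bound, d(x,y) equals the angle between ν(x) and ν(y), up to a uniform o(1). A triangle on a unit sphere has perimeter at most 2π, so L_S ≤ 2π + o(1). On any geodesic, the points γ(0), γ(2π/3), γ(4π/3) have mutual distances 2π/3 + o(1). Hence L_S = 2π + o(1).

Take a maximizing triple. Its sides are at least 2π/5 − o(1), and they cannot all equal 4π/5. Say d(x₁,x₂) < 4π/5. Let u and u′ be the unit directions of the two sides leaving x₁.

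- If u and u′ were linearly independent, we could move x₁ along the distance circle about x₃ and increase L.
- If u = u′, one side would be the sum of the other two, giving L ≤ 8π/5.

Thus u = −u′. The same argument applies at x₂. The three sides therefore form a single geodesic loop at x₃ of length L_S. Cut this loop into three equal arcs. They are minimizing by (i), and their endpoints give the required triple. ∎

## 5. The wave trace excludes small components

**Proposition 5.** *Fix 0 < α < 1/10. Let Z_j be the disjoint union of the j-th terms of a nonempty finite collection of asymptotically round sequences. Let P_j be the direct sum of their operators P_S. For all large j, the distribution Tr e^{−itP_j} has a singularity in [2π − 3α, 2π + 3α].*

No nondegeneracy of the closed geodesics is assumed.

*Proof.* Fix a large j and write P = P_j. Constants in this proof may depend on j. Suppose there is no such singularity.

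*Step 1: an oscillatory integral.* Define
$$\chi(t)=\exp\Big(-\frac1{\alpha^2-(t-2\pi/3)^2}\Big)\quad\text{for }|t-2\pi/3|<\alpha,$$
and χ = 0 elsewhere. Then |χ^{(k)}| ≤ C_k χ^{11/12} for every k. Set
$$W_\lambda=\int\chi(t)e^{it(\lambda-P)}dt.$$
Our assumption implies
$$\operatorname{Tr}W_\lambda^3=\int(\chi*\chi*\chi)(t)\,e^{it\lambda}\operatorname{Tr}e^{-itP}\,dt=O(\lambda^{-\infty})\tag{9}$$
as λ → +∞.

By Lemma 4(i), formula (2) applies on supp χ. Insert it and expand the amplitude about θ = λ. On each component, with d = d(x,y), this gives the uniform expansion
$$W_\lambda(x,y)\sim2\pi e^{i\lambda d}\sum_{k\ge0}\frac{(-i)^k}{k!}\chi^{(k)}(d)\,\partial_\theta^ka(x,y,\lambda).$$

Let X be the disjoint union of the six-dimensional manifolds S × S × S, over the components S of Z_j. On X put
$$\omega=\chi(d(x_1,x_2))\,\chi(d(x_2,x_3))\,\chi(d(x_3,x_1)).$$
Multiply three kernels, integrate over X, and divide by a nonzero constant times λ^{3/2}. Then (9) yields
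$$\sum_{n=0}^{12}\lambda^{-n}\int_Xe^{i\lambda L}A_n=O(\lambda^{-13}),\tag{10}$$
where
$$A_0=\omega\,(J_1J_2J_3)^{-1/2}e^{-i(\beta_1+\beta_2+\beta_3)},\qquad|A_n|\le C\omega^{11/12}.$$
The subscripts 1, 2, 3 refer to the three sides.

By (6), β₁ + β₂ + β₃ = −εL/2 + o(1) as j → ∞. Also |L − 2π| ≤ 3α on supp ω. For either sign ε, the cosine of this phase is thus at most −1/2 when j is large. Hence
$$\operatorname{Re}A_0\le-c\,\omega\quad\text{on all of }X,\qquad c>0.\tag{11}$$

Let L_* be the largest of the numbers L_S. Since 2π/3 + α < 4π/5, we have L ≤ L_* on supp ω. By Lemma 4(ii), L = L_* at some point where ω > 0.

*Step 2: imaginary frequencies.* Define
$$G(z)=\sum_{n=0}^{12}z^{-n}\int_Xe^{iz(L-L_*)}A_n .$$
This function is holomorphic and bounded on {Im z ≤ 0, |z| ≥ 1}. By (10), it is O(z^{−13}) on the positive real axis.

The holomorphic function $z^{13}G(z)\overline{G(-\bar z)}$ has polynomial growth in this region and is bounded on its boundary. By the Phragmén–Lindelöf principle it is bounded. At z = −iτ this gives
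$$|G(-i\tau)|\le C\tau^{-13/2}\qquad(\tau\ge1).\tag{12}$$

On the other hand, put μ(τ) = ∫_X e^{τ(L−L_*)} ω. The function L is Lipschitz. Integrating over a ball of radius 1/τ about a maximum point where ω > 0 therefore gives μ(τ) ≥ cτ^{−6} for large τ. By Hölder's inequality,
$$\int_Xe^{\tau(L-L_*)}\omega^{11/12}\le C\mu(\tau)^{11/12}\le C\tau^{1/2}\mu(\tau).$$
Together with (11), this shows that for large τ
$$|G(-i\tau)|\ge\big(c-C\tau^{-1/2}\big)\mu(\tau)\ge c'\tau^{-6}.$$
This contradicts (12). ∎

**Corollary 6.** *There is ρ₀ > 0 such that ρ(S) ≥ ρ₀ for every boundary component S of every member of 𝓕.*

*Proof.* Suppose not. By Lemma 1, we can choose members Ω_j with a fixed number of labelled boundary components such that, for each label, ρ either stays bounded below or tends to zero. The second case occurs for at least one label.

Lemma 3 assigns a radius to each component of the second kind. Let r_j → 0 be the smallest of these radii. Pass to a subsequence along which the ratio of each radius to r_j converges in [1,∞].

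Dilate Ω_j by 1/r_j. Let Z_j be the union of the components with limiting ratio 1. It is nonempty, and its components are asymptotically round. By Lemmas 2 and 4(i), there is α ∈ (0,1/10) such that, for large j, no other component has a closed geodesic of length at most 2π + 4α.

By (F4) and Proposition 5, the wave trace of the dilated domain has a singularity in [2π − 3α, 2π + 3α]. By (3), it is smooth on (0, t₀/r_j). This is a contradiction for large j. ∎

The area is fixed, so Σ is now covered by a bounded number of uniformly bi-Lipschitz charts of fixed radius. Thus the Sobolev inequalities
$$\|v\|_p\le C_p\|v\|_{W^{1,2}}\quad(p<\infty),\qquad\|v\|_\infty\le C\|v\|_{W^{1,4}}\tag{13}$$
hold uniformly on 𝓕. They extend to tensors by Kato's inequality. In particular, Lemma 1 gives
$$\|h\|_p\le C_p\quad\text{for every }p<\infty.\tag{14}$$

## 6. The higher residues

Fix k ≥ 1 and put m = 2k. Call the integral of a contraction of (1) *lower order* if ∑i_l ≤ 2k − 1. Equivalently, q + w ≥ 3.

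**Proposition 7.** *There is a universal constant c_k > 0 such that*
$$\operatorname{Res}\Lambda^{2k}=c_k\int_\Sigma|\nabla^kh|^2+\text{a universal combination of lower order terms}.\tag{15}$$

*Proof.*

*Step 1: the form of the leading term.* The case q = 1, w = 0 has an odd number of indices and admits no complete contraction. So the only terms in (F2) that are not lower order have q = 2 and w = 0. Integration by parts turns these into contractions of ∇^k h ⊗ ∇^k h.

By the Codazzi, Ricci and Gauss equations, permuting the indices of one factor changes such an integral by lower order terms. We may therefore treat ∇^k h as totally symmetric. The two factors have the same number of internal traces. One trace can be removed from each by the identity
$$\int\nabla_aV_{aI}\,\nabla_bV_{bI}=\int\nabla_bV_{aI}\,\nabla_aV_{bI}+\int K*V*V.$$
Here V is a partial trace of ∇^{k−1}h, I denotes its remaining indices, and ∗ denotes a sum of contractions. The last integral is lower order. Repeating this proves (15) with some universal real number c_k.

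*Step 2: a test family.* Let 𝕋² = (ℝ/2πℤ)² and η(x) = 2cos x₁. Consider the flat region {z ≤ εη(x)} in 𝕋² × ℝ, for small real ε. Let Λ_ε be its Dirichlet-to-Neumann operator for bounded harmonic functions, acting on functions of x.

Truncating the region at z = −1 does not change the symbol on the top boundary, and the flat bottom has zero residue. So (15) applies. Every nonvanishing lower order term contains at least three factors of h or its derivatives. Therefore
$$\operatorname{Res}\Lambda_\varepsilon^m=2c_k|\mathbb T^2|\,\varepsilon^2+O(\varepsilon^3).\tag{16}$$

The Λ_ε form a smooth family of classical pseudodifferential operators. Write their Taylor expansion as Λ₀ + εΛ₁ + ε²Λ₂ + …. Following Craig–Sulem [CS], we find the coefficients by testing on the harmonic functions e^{iξ·x+|ξ|z}, for ξ ∈ ℤ²:
$$\sqrt{1+\varepsilon^2|\nabla\eta|^2}\;\Lambda_\varepsilon\big(e^{i\xi\cdot x+\varepsilon|\xi|\eta}\big)=\big(|\xi|-i\varepsilon\,\xi\cdot\nabla\eta\big)e^{i\xi\cdot x+\varepsilon|\xi|\eta}.$$
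Put a = |ξ| and b_± = |ξ ± e₁|. Comparing powers of ε in the Fourier basis shows that Λ₀ is multiplication by a, and that
$$(\Lambda_1)_{\xi\pm e_1,\xi}=(\Lambda_1)_{\xi,\xi\pm e_1}=-\tfrac12\big(1-(a-b_\pm)^2\big),$$
$$(\Lambda_2)_{\xi,\xi}=-\frac a2\sum_\pm(a-b_\pm)^2 .$$
All other entries of Λ₁ vanish.

Since Res is a trace, the coefficient of ε² in (16) is Res Q, where
$$Q=m\Lambda_0^{m-1}\Lambda_2+\frac m2\sum_{i+j=m-2}\Lambda_0^i\Lambda_1\Lambda_0^j\Lambda_1 .$$
Its diagonal entries are Q_{ξ,ξ} = p(a,b₊) + p(a,b₋), with
$$p(a,b)=\frac m2\Big[-a^m(a-b)^2+\frac14\big(1-(a-b)^2\big)^2\sum_{i+j=m-2}a^ib^j\Big].$$

On a torus, the diagonal entries have the same asymptotic expansion as the x-average of the full symbol. The two signs contribute equally to the residue, by the symmetry ξ ↦ −ξ. Comparing with (16), we see that c_k is the coefficient of log R in the large-R expansion of
$$\int_{|\xi|<R}p(|\xi|,|\xi+e_1|)\,d\xi.$$

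*Step 3: positivity.* Write b = b₊ and use elliptic coordinates
$$a+b=s\ge1,\qquad b-a=\cos\theta,\qquad d\xi=\frac{ab}{\sqrt{s^2-1}}\,ds\,d\theta,\qquad 0\le\theta<2\pi.$$
The ellipse {s = 2R} has polar radius R + O(1), with an expansion in integer powers of R. Replacing the disc by the region inside this ellipse therefore leaves the coefficient of log R unchanged.

For a polynomial Y, the coefficient of s^{−1} in the expansion of Y(s)/√(s²−1) at infinity is (2π)^{−1}∫₀^{2π} Y(cos φ) dφ. One checks this on monomials. Consequently
$$c_k=2\pi\,\mathbb E[ab\,p(a,b)],\qquad a=\frac{\cos\phi-\cos\theta}2,\quad b=\frac{\cos\phi+\cos\theta}2,\tag{17}$$
where 𝔼 is the average over (φ,θ) ∈ [0,2π]².

The distribution of (a,b) is invariant under changing the sign of either variable separately. Moreover, v := 1 − a² − b² is nonnegative. So for nonnegative integers l, i, j we have 𝔼[v^l a^i b^j] ≥ 0, and this average vanishes unless i and j are both even.

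Since 1 − (a−b)² = v + 2ab, the second term of p contributes a nonnegative amount to (17). In the first term only the monomial a^{m+2}b² survives. As m is even,
$$c_k\ge2\pi m\,\mathbb E[a^{m+2}b^2]>0.\qquad∎$$

As a check, 𝔼[a²b²] = 1/64 and 𝔼[a⁴b²] = 𝔼[a²b⁴] = 1/256, so (17) gives c₁ = π/32. This agrees with the coefficient π/8 of |∇H|² in (F3), because ∫|∇h|² = 4∫|∇H|² modulo lower order terms.

**Proof of Theorem B(a).** Consider a lower order term. The covariant derivative of a factor of 𝓡 is a sum of factors of the same kind, some multiplied by h. Thus integration by parts does not increase ∑i_l, and we may arrange that every i_l is at most k.

Hamilton's interpolation inequality [Ha, §12] says that tensors on a closed surface satisfy
$$\|\nabla V\|_{2r}^2\le2r\,\|\nabla^2V\|_{p'}\|V\|_{p''},\qquad\frac1r=\frac1{p'}+\frac1{p''},\quad r\ge1.$$
Iterating it gives, for 2 ≤ p < ∞ and 0 ≤ i ≤ k,
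$$\|\nabla^ih\|_{p_i}\le C(k,p)\,\|\nabla^kh\|_2^{i/k}\|h\|_p^{1-i/k},\qquad\frac1{p_i}=\frac i{2k}+\frac{1-i/k}p .$$
For p ≥ 2kq we have ∑1/p_{i_l} ≤ (2k−1)/(2k) + q/p ≤ 1. By Hölder's inequality, the area bound and (14), the term is at most C(1 + ‖∇^k h‖₂)^{2−1/k} in absolute value.

Since Res Λ^{2k} is constant on 𝓕, Proposition 7 gives
$$c_k\|\nabla^kh\|_2^2\le C\big(1+\|\nabla^kh\|_2\big)^{2-1/k},$$
with C depending on k. Hence ‖∇^k h‖₂ is bounded for every k. The inequalities (13) then bound all these derivatives, first in L⁴ and then in L^∞. The number of components was bounded in Lemma 1. ∎

## 7. The collar

**Proof of Theorem B(b).** First note that F(int Ω) and F(Σ) are disjoint. Otherwise, since F is open on the interior, two distinct interior points would have the same image.

The bounds on h and on the ambient curvature give a uniform lower bound on the focal distance of Σ. We may assume that δ = δ(Ω) is smaller than a small uniform constant. By the boundary version of Klingenberg's lemma, there is then a geodesic chord of length 2δ, with interior in int Ω, that meets Σ orthogonally at both ends.

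Take normal coordinates (x,z) ∈ ℝ² × ℝ on M at the image of one endpoint, with the chord along the z-axis. By part (a), there is a uniform r₀ > 0 such that neighbourhoods in Σ of the two endpoints map onto graphs z = u_±(x) over |x| < r₀, where
$$u_-(0)=0,\quad u_+(0)=2\delta,\quad Du_\pm(0)=0,\quad|D^2u_\pm|\le C,\quad|u_\pm|<r_0/2 .$$

Let V be the component of F^{−1}{|x| < r₀, |z| < r₀} that contains the chord. It contains the sheet of Σ that maps to the lower graph. The set V∖Σ is connected, and its image misses both graphs. So F maps it injectively into {u₋ < z < u₊}. It follows that
$$\operatorname{Vol}\big(V\cap\{|x|\le2s\}\big)\le Cs^2(\delta+s^2)\qquad(s\le r_0/4).$$

Fix a nonzero ϑ ∈ C_c^∞(1,2). Define v_s = ϑ(|x|/s) on V and v_s = 0 elsewhere. Its support is a compact subset of the relatively open set V, so v_s is smooth on Ω. Moreover,
$$\int_\Omega|dv_s|^2\le C(\delta+s^2),\qquad\int_\Sigma v_s^2\ge cs^2 .$$

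Take all s = 2^{−i}r₀ with i ≥ 2 and s ≥ √δ. This gives at least ½log₂(1/δ) − C functions with disjoint supports and Steklov Rayleigh quotients at most C. The min–max principle proves (b). ∎

## 8. Proof of Theorem A

By Theorem B, the boundaries Σ_j have uniformly bounded derivatives of h. Since the spectrum is now fixed, the collar widths are also bounded below.

In normal coordinates of M, the sheets of F_j(Σ_j) are therefore graphs of uniform size with uniform C^k bounds. Fix δ > 0 so small that, on collars of width 2δ, the normal exponential maps are embeddings and they and their local inverses have uniform C^k bounds for every k.

*The domains can be placed in one compact set.* This is automatic if M is closed, and then we take I_j = id. Otherwise M is ℝ³ or ℍ³. By Corollary 6 and the area bound, F_j(Σ_j) lies in a bounded number of closed balls of bounded radius. By repeatedly replacing two intersecting balls with a larger one, we can make the balls disjoint.

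The complement of these balls is connected and unbounded. It misses the frontier of the bounded open set F_j(int Ω_j), so it misses that set. Being connected, the domain lies in one of the balls. Move the centre of that ball to a fixed point by an orientation-preserving isometry I_j, and absorb I_j into F_j.

*The inner parts converge.* Choose a smooth function ψ that is 0 on [0,δ/4] and 1 on [3δ/4,∞), with ψ′ > 0 in between and ψ(δ/2) = 1/2. Define u_j on M by
$$u_j(F_j(y))=\psi(\operatorname{dist}(y,\Sigma_j)),$$
and u_j = 0 outside F_j(Ω_j).

The functions u_j are smooth, with uniform C^k bounds, and |du_j| ≥ c wherever 1/4 ≤ u_j ≤ 3/4. A subsequence converges smoothly to a function u for which 1/2 is a regular value. Put Ω = {u ≥ 1/2}. By the implicit function theorem, for large j there are diffeomorphisms Ψ_j of M, isotopic to the identity and converging smoothly to it, such that
$$\Psi_j(\Omega)=\{u_j\ge1/2\}=F_j(\Omega_j'),\qquad\Omega_j'=\{\operatorname{dist}(\cdot,\Sigma_j)\ge\delta/2\}.$$

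*Restoring the collars.* Fix a diffeomorphism [δ/2,δ] → [0,δ] that is the identity near δ. Applying it to the normal coordinate defines diffeomorphisms Θ_j: Ω′_j → Ω_j. Set
$$\Phi_j=\Theta_j\circ F_j^{-1}\circ\Psi_j:\Omega\to\Omega_j.$$
The maps F_j∘Φ_j have uniform C^k bounds and uniformly invertible differentials. A subsequence therefore converges smoothly to an immersion F.

Suppose F(y) = F(y′) for distinct interior points y and y′. By the inverse function theorem, F_j∘Φ_j would take this value near both y and y′ for large j, which is impossible. So (Ω,F) is a domain. The pulled-back metrics converge smoothly, so each Steklov eigenvalue converges by min–max. Thus Ω has the given spectrum.

Finally, if F_j is an embedding, its image is ambiently isotopic to F_j(Ω′_j), and hence to {u ≥ 1/2}. The isometries I_j are also isotopic to the identity. So every sequence in the family has a subsequence of a single diffeomorphism type and, in the embedded case, a single isotopy class. This proves the finiteness statements. ∎

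## 9. Remarks

**The residues alone do not suffice.** Remove two disjoint round balls of radii r₁, r₂ from a ball of radius R in ℝ³. All Res Λ^m with m ≥ 1 vanish, and a₂ = 1. The invariants a₀ and a₁ depend only on R² + r₁² + r₂² and R − r₁ − r₂. These can be held fixed while r₂ → 0. This is the degeneration excluded in §5.

**Theorem A needs more than asymptotic isospectrality.** Moving a hole towards the outer boundary changes Λ only by a smoothing operator. This gives an asymptotically isospectral family whose collar widths tend to zero. So the counting function cannot be removed from Theorem B(b).
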